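\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{tikz}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\I}{\mathcal I}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\tP}{\widetilde P}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Endpoint well-posedness for the Zakharov system]{Endpoint local well-posedness for the Zakharov system in dimension $d\leqslant 3$}
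\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional Zakharov system is locally well-posed for large data in the critical space $L^2\times H^{-1/2}\times H^{-3/2}$. More generally, for $d\le3$ we construct a real-analytic local flow on $H^s\times H^l\times H^{l-1}$ for every pair $(s,l)$ that is not excluded by the known counterexamples to $C^2$ dependence. The range of exponents is therefore sharp, with all endpoints decided. The main tool is an inhomogeneous estimate of Stein--Tomas type, in a mixed norm whose counterpart is propagated by the wave equation.
\end{abstract}
\maketitle

\section{Introduction}
The Zakharov system \cite{Z}
\begin{equation}\label{Z}
i\partial_tu+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2
\end{equation}
describes Langmuir waves in a plasma. It couples the envelope $u:\R^{1+d}\to\mathbb C$ of the electric field to the fluctuation $n:\R^{1+d}\to\R$ of the ion density. We prescribe
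\begin{equation}\label{data}
(u,n,\partial_tn)|_{t=0}=(u_0,n_0,n_1)\in\HH^{s,l}:=H^s(\R^d;\mathbb C)\times H^l(\R^d;\R)\times H^{l-1}(\R^d;\R).
\end{equation}
The critical exponents in the sense of \cite{GTV} are $(s,l)=(\frac{d-3}2,\frac{d-4}2)$. In the physical dimension $d=3$ this is the point $(0,-\frac12)$.

\subsection{Known results}
Following work of Ozawa--Tsutsumi \cite{OT} and Bourgain--Colliander \cite{BC}, Ginibre, Tsutsumi and Velo \cite{GTV} developed a local theory in every dimension. For $d=1$ it covers $-\frac12<s-l\le1$, $2s\ge l+\frac12\ge0$. For $d=2$, the point $(0,-\frac12)$ was reached by Bejenaru, Herr, Holmer and Tataru \cite{BHHT}. For $d=3$, Bejenaru and Herr \cite{BH} treated $l>-\frac12$, $l\le s\le l+1$, $2s>l+\frac12$, using a trilinear estimate which loses a logarithm. Sanwal \cite{S} then proved local well-posedness for all $d\le3$ in the open region
\begin{equation}\label{open}
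l>-\tfrac12,\qquad \max\{l-1,\tfrac l2+\tfrac14\}<s<l+2,
\end{equation}
and left the critical point in $d=3$ as an open problem. Chen and Wu \cite{CW} obtained the boundary half-line $s=l-1$, $l\ge3$, for $d=2,3$. For $d\ge4$ the exact range was found by Candy, Herr and Nakanishi \cite{CHN}.

In the negative direction, Domingues and Santos \cite[Theorems 1.2, 1.3]{DS}, extending \cite{H,BHHT}, showed in every dimension that the solution map into $C([0,T];\HH^{s,l})$ is not $C^2$ at the origin if $l<-\frac12$, $2s<l+\frac12$, $s>l+2$ or $s<l-1$. The examples in \cite[Section 9]{CHN}, which apply in every dimension (see also \cite[Section 1.2]{G}), give the same conclusion at $(s,l)=(\frac d2,\frac d2-2)$ and $(\frac d2,\frac d2+1)$. For $d=3$ these are two corners of \eqref{open}. Grube \cite{G} proved norm inflation in most of the exterior of \eqref{open}.

We prove well-posedness at every point that these counterexamples leave. The spaces $S^0$ and $W^{-1/2}$ in the statement are defined in Section \ref{sec:spaces}, and the product $nu$ in Section \ref{sec:multi}.

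\begin{theorem}\label{main}
Let $d\le3$ and
\begin{equation}\label{range}
l\ge-\tfrac12,\qquad \max\{l-1,\tfrac l2+\tfrac14\}\le s\le l+2,\qquad
(s,l)\ne(\tfrac32,-\tfrac12),(\tfrac32,\tfrac52)\ \text{ if }d=3.
\end{equation}
For every point of $\HH^{s,l}$ there are a neighbourhood $\mathcal O$ and a time $T>0$ with the following properties.
\begin{enumerate}
\item For all data in $\mathcal O$, the problem \eqref{Z}--\eqref{data} has a solution with $(u,n,\partial_tn)\in C([0,T];\HH^{s,l})$. It is unique among the solutions in $C([0,T];\HH^{0,-1/2})$ for which $(u,n)$ extends to an element of $S^0\times W^{-1/2}$.
\item The solution map $\mathcal O\to C([0,T];\HH^{s,l})$ is real-analytic, and data in $H^\infty$ give solutions in $C([0,T];H^\infty)$.
\end{enumerate}
If $d\le2$ or $l>-\frac12$, then $\mathcal O$ can be any ball centred at the origin, with $T$ depending on its radius.
\end{theorem}

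\begin{remark}
\textbf{(i)} By the results quoted above, a $C^2$ local flow exists for $d\le3$ if and only if \eqref{range} holds. To our knowledge, Theorem \ref{main} is new at all boundary points other than those from \cite{GTV,BHHT,CW} listed above. For $d=3$ the new points include the critical point, the two edges issuing from it, and the half-line $s=l+2$; see Figure \ref{fig}.

\textbf{(ii)} For $d=3$ and $(s,l)=(\frac12,-\frac12)$ there is no Lipschitz bound that is uniform on large balls; compare \cite[Proposition 3.2]{GTV}. Indeed, let $\Phi$ be the ground state of $-\Delta\Phi+\Phi=\Phi^3$. The standing waves $u=\lambda e^{i\lambda^2t}\Phi(\lambda x)$, $n=-|u|^2$ are bounded in $\HH^{1/2,-1/2}$ as $\lambda\to\infty$, and nearby ones get out of phase in arbitrarily short time. These data leave every compact set, so there is no conflict with Theorem \ref{main}.

\textbf{(iii)} For a time-independent $n$, the critical resonant interaction in $d=3$ is controlled by the $L^4_xL^2_t$ estimate that follows from the Stein--Tomas theorem and the resolvent bounds of Kenig, Ruiz and Sogge \cite{KRS}. Estimates of this kind were applied to time-dependent potentials by Ruiz and Vega \cite{RV}. Our observation is that a Schr\"odinger wave of frequency $\lambda$ crosses a unit cube in time $\lambda^{-1}$, and that a solution of the wave equation of frequency at most $\lambda$ is essentially frozen during that time. We prove a stronger estimate adapted to these space-time boxes (Proposition \ref{prop:S}), using analytic interpolation as in \cite{KRS}. It replaces the trilinear estimate of \cite{BH} and loses nothing. Norms built on unit cubes go back to \cite{KPV}.

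\textbf{(iv)} For $s\ge l+1$ we trade space regularity for time regularity. This idea is due to Kato \cite{K}; see \cite{P} for fractional orders and \cite{OT,CHN,S} for its use in the Zakharov system. For $s\le l$ we use extra regularity at high modulation, as in \cite{CHN,S}.
\end{remark}

\begin{figure}[ht]
\begin{tikzpicture}[scale=0.95]
\fill[gray!30] (2,4)--(-0.5,1.5)--(-0.5,0)--(2.5,1.5)--(4,3)--(4,4)--cycle;
\draw[->] (-1.2,0)--(4.3,0) node[right]{$l$};
\draw[->] (0,-0.3)--(0,4.2) node[above]{$s$};
\foreach \x in {1,2,3,4} \draw (\x,0.05)--(\x,-0.05) node[below]{\small $\x$};
\draw[very thick] (2,4)--(-0.5,1.5)--(-0.5,0)--(2.5,1.5)--(4,3);
\fill (-0.5,0) circle (2.5pt);
\filldraw[fill=white] (-0.5,1.5) circle (2.5pt);
\filldraw[fill=white] (2.5,1.5) circle (2.5pt);
\node[rotate=45] at (0.9,3.25) {\small $s=l+2$};
\node[rotate=45] at (3.45,2.1) {\small $s=l-1$};
\node[rotate=26.5] at (1.4,0.63) {\small $2s=l+\frac12$};
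\node[rotate=90] at (-0.85,0.8) {\small $l=-\frac12$};
\end{tikzpicture}
\caption{The region \eqref{range}. The boundary is included, except for the two circled corners when $d=3$.}\label{fig}
\end{figure}

\subsubsection{Outline}
Section 2 contains the function spaces, the linear estimates and a dyadic trilinear estimate. The Schr\"odinger non-linearity is estimated in Section 3 and the wave non-linearity in Section 4. Theorem \ref{main} is proved in Section 5.

\section{Notation and preliminaries}
Throughout, $d\le3$. We write $L^qL^p=L^q_tL^p_x(\R\times\R^d)$ and $L^2=L^2L^2$, with inner product $\jp{\cdot,\cdot}$. We also put $\jp x=(1+|x|^2)^{1/2}$ and $\delta_hf(t)=f(t+h)-f(t)$.

\subsection{Rescaled system}
For $\kappa\in\{1,\frac12,\frac14,\dots\}$ let
\begin{equation}\label{scale}
u^\kappa(t,x)=\kappa^{3/2}u(\kappa^2t,\kappa x),\qquad n^\kappa(t,x)=\kappa^2n(\kappa^2t,\kappa x),
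\end{equation}
and $u_0^\kappa=\kappa^{3/2}u_0(\kappa\,\cdot)$, $n_0^\kappa=\kappa^2n_0(\kappa\,\cdot)$, $n_1^\kappa=\kappa^3n_1(\kappa\,\cdot)$. Solving \eqref{Z}--\eqref{data} on $[0,\kappa^2]$ is the same as solving
\begin{equation}\label{Zk}
i\partial_tu^\kappa+\Delta u^\kappa=n^\kappa u^\kappa,\qquad \partial_t^2n^\kappa-\kappa^2\Delta n^\kappa=\kappa\Delta|u^\kappa|^2
\end{equation}
on $[0,1]$ with data $(u_0^\kappa,n_0^\kappa,\kappa n_1^\kappa)$. The constants implicit in $\lesssim$ never depend on $\kappa$.

\subsection{Fourier multipliers}
Fix an even $\chi\in C_c^\infty(\R)$ with $\one_{[-1,1]}\le\chi\le\one_{[-2,2]}$. The letters $\lambda,\mu,\nu$ range over $\{1,2,4,\dots\}$. Let $P_{\le\lambda}=\chi(|\nabla|/\lambda)$, $P_1=P_{\le1}$, $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ for $\lambda\ge2$, and $f_\lambda=P_\lambda f$. With $\phi(\xi)=\chi(|\xi|/2)-\chi(4|\xi|)$, put $\tP_1=P_{\le2}$ and $\tP_\lambda=\phi(D/\lambda)$ for $\lambda\ge2$, so that $\tP_\lambda P_\lambda=P_\lambda$. A function \emph{has frequency $\lambda$} if its spatial Fourier support lies in the support of the symbol of $\tP_\lambda$. In the time variable we use $P^{(t)}_{\le L}=\chi(|\partial_t|/L)$ and $P^{(t)}_{>L}=1-P^{(t)}_{\le L}$.

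Let $\omega$ be one of $\omega_S(\xi)=-|\xi|^2$ and $\omega_W(\xi)=\kappa|\xi|$. For $L\ge1$, the damped Duhamel operator
\[
K^LF(t)=\int_{-\infty}^te^{-L(t-t')}e^{i(t-t')\omega(D)}F(t')\,dt'
\]
has symbol $(L+i(\tau-\omega(\xi)))^{-1}$. It commutes with $\delta_h$ and maps $L^2$ into $C(\R;L^2_x)$. We write $K=K^1$, and $K_S$ or $K_W$ to indicate $\omega$. Finally, $\Pi_L$ is the Fourier projection onto $\{\jp{\tau-\omega(\xi)}\ge L\}$.

\subsection{Function spaces}\label{sec:spaces}
Let $Q$ run over the unit cubes with vertices in $\mathbb Z^d$, and $I$ over the intervals $I_j=[j/\lambda,(j+1)/\lambda)$, $j\in\mathbb Z$. Define
\[
\nm f_{Z_\lambda^{p,q}}=\Big\lVert\,\big\lVert\,\nm f_{L^p_x(Q;L^q_t(I))}\big\rVert_{\ell^q_I}\Big\rVert_{\ell^p_Q}.
\]
This is a mixed Lebesgue norm, so H\"older's inequality, duality and complex interpolation take their usual form \cite{BP}, and $Z^{2,2}_\lambda=L^2$. Space-time translations are uniformly bounded on $Z^{p,q}_\lambda$, and hence convolution with a finite measure is bounded. Comparable values of $\lambda$ give comparable norms. From Minkowski's inequality and the definition,
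\begin{equation}\label{mink}
\nm f_{Z_\lambda^{p,2}}\le\nm f_{L^2L^p}\quad(p\ge2),\qquad
\nm f_{L^\infty L^2}\le\nm f_{Z_\lambda^{2,\infty}}\le\nm f_{Z_\mu^{2,\infty}}\quad(\mu\le\lambda).
\end{equation}
We measure modulation by $\nm u_{B_\omega}=\sup_{L\ge1}L^{1/2}\nm{\Pi_Lu}_{L^2}$, which dominates $\nm u_{L^2}$. The usual description of Besov norms by differences gives
\begin{equation}\label{besov}
\nm u_{B_\omega}\sim\nm g_{L^2}+\sup_{h\ne0}|h|^{-1/2}\nm{\delta_hg}_{L^2},\qquad g(t)=e^{-it\omega(D)}u(t).
\end{equation}
The dyadic norms are
\begin{align*}
\nm u_{S_\lambda}&=\lambda^{1/4}\nm u_{Z_\lambda^{4,2}}+\lambda^{-1/2}\nm u_{L^2L^\infty}+\nm u_{L^\infty L^2}+\nm u_{B_{\omega_S}},\\
\nm v_{W_\mu}&=\nm v_{Z_\mu^{2,\infty}}+\nm v_{L^2}+\mu\sup_{|h|\le\mu^{-2}}\nm{\delta_hv}_{L^2}.
\end{align*}
The second is independent of $\kappa$ and invariant under complex conjugation. For $a\in\R$ and $0\le\theta\le1$ let
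\[
\nm u_{S^a}^2=\sum_\lambda\lambda^{2a}\nm{u_\lambda}_{S_\lambda}^2,\qquad
[u]_{S^a,\theta}^2=\sum_\lambda\lambda^{2a}\sup_{0<|h|\le1}|h|^{-2\theta}\nm{\delta_hu_\lambda}_{S_\lambda}^2 .
\]
We define $\nm v_{W^a}$ and $[v]_{W^a,\theta}$ in the same way, and put $\nm f_{\CC^a}^2=\sum_\lambda\lambda^{2a}\nm{f_\lambda}_{L^\infty L^2}^2$.

The class $S^0\times W^{-1/2}$ is invariant under translations. It is also invariant under \eqref{scale} and its inverse, since for fixed $\kappa$ these shift the dyadic blocks, regroup finitely many of them, and change the cubes and intervals by bounded factors. Multiplication by $\one_J(t)$ is bounded on $S^0$ and $W^{-1/2}$, uniformly in the interval $J$. This follows from \eqref{besov} and
\[
\nm{\delta_h(\one_Jg)}_{L^2}\le\nm{\delta_hg}_{L^2}+(2|h|)^{1/2}\nm g_{L^\infty L^2}.
\]

For $(s,l)$ as in \eqref{range} we shall iterate in Banach spaces $\X\subset C(\R;H^s)$ and $\Y\subset C(\R;H^l)$. There are three regimes and one exceptional point. The critical point belongs to the first regime.

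\smallskip\noindent\textbf{Case A: $l<s<l+1$.} We use the norms of $S^s$ for $\X$ and of $W^l$ for $\Y$.

\smallskip\noindent\textbf{Case B: $s\le l$.} Here $s\ge\frac12$, and $s=\frac12$ forces $l=\frac12$. Put $\sigma=l-1$ if $s>\frac12$, and $\sigma=-\frac14$ if $s=\frac12$. Thus $l-1\le\sigma\le s$. Let
\[
\nm u_\X=\nm u_{S^s}+\nm{(i\partial_t+\Delta)u}_{L^2H^\sigma},\qquad \nm v_\Y=\nm v_{W^{s-1/2}}+\nm v_{\CC^l}.
\]

\noindent\textbf{Case C: $s\ge l+1$ and $(d,s,l)\ne(3,\frac12,-\frac12)$.} Put $\theta=\frac{2s}3$ if $(d,l)=(3,-\frac12)$, and $\theta=s-l-1$ otherwise. Let $\X=\X_{s,\theta}$ and $\Y=\Y_{l,\theta}$, where
\[
\nm u_{\X_{s,\theta}}=\nm u_{S^{s-\theta}}+[u]_{S^{s-2\theta},\theta}+\nm u_{\CC^s},\qquad
\nm v_{\Y_{l,\theta}}=\nm v_{W^l}+[v]_{W^{l-\theta},\theta}.
\]

\noindent\textbf{Case D: $(d,s,l)=(3,\frac12,-\frac12)$.} Let $\Y=\Y_{-1/2,1/4}$, and let $\X$ be the complex interpolation space $[\X_-,\X_+]_{1/2}$, where
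\[
\X_-=\X_{2/5,1/4}\cap S^{2/5},\qquad \X_+=\X_{3/5,1/4}.
\]
Then $\X\hookrightarrow\X_{2/5,1/4}$. Interpolating the maps $u\mapsto u(t)$ and using the density of $\X_-\cap\X_+$, we see that $\X$ embeds in the bounded continuous $H^{1/2}$-valued functions.

\smallskip
In all cases $\X\times\Y\hookrightarrow S^0\times W^{-1/2}$.

\subsection{Linear estimates}
The next proposition is the heart of the paper. For fixed $\lambda$ let
\[
\nm u_{E_1}=\lambda^{1/4}\nm u_{Z_\lambda^{4,2}},\qquad \nm u_{E_2}=\lambda^{-1/2}\nm u_{L^2L^\infty}.
\]
The dual norms are $\nm F_{E_1'}=\lambda^{-1/4}\nm F_{Z_\lambda^{4/3,2}}$ and $\nm F_{E_2'}=\lambda^{1/2}\nm F_{L^2L^1}$.

\begin{proposition}\label{prop:S}
For $i,j\in\{1,2\}$ and $F\in L^2$ we have $\nm{K_S\tP_\lambda F}_{E_i}\lesssim\nm F_{E_j'}$.
\end{proposition}

\begin{proof}
The kernel of $e^{it\Delta}\tP_\lambda$ is $O(\min\{\lambda^d,|t|^{-d/2}\})$, and
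\begin{equation}\label{disp}
\int_\R\min\{\lambda^d,|t|^{-d/2}\}e^{-|t|}\,dt\lesssim\lambda .
\end{equation}
This gives the case $i=j=2$. The map $F(t,x)\mapsto\overline{F(-t,x)}$ preserves our norms and intertwines $K_S\tP_\lambda$ with its adjoint. So it remains to treat $E_1'\to E_1$ and $E_2'\to E_1$.

\smallskip\noindent\textbf{Step 1. Decomposition of the kernel.}
By \eqref{mink} and Bernstein's inequality, $P_{\le4\lambda}$ maps $L^2\to E_i$ and $E_j'\to L^2$ with norm $O(\lambda)$. This settles $\lambda=1$. For $\lambda\ge2$ it settles the part of the kernel cut off by $\chi(\lambda^2t)$, whose norm on $L^2$ is $O(\lambda^{-2})$.

Let $\psi(t)=\one_{t>0}(\chi(t)-\chi(2t))$. The rest of the kernel is $\sum_\rho k_\rho$, where $\rho\in2^{\mathbb Z}$, $\rho\ge2\lambda^{-2}$, and
\[
k_\rho(t,x)=\psi(t/\rho)e^{-t}(4\pi it)^{-d/2}e^{i|x|^2/(4t)}\int e^{-iy\cdot x/(2\lambda t)}e^{i|y|^2/(4\lambda^2t)}\check\phi(y)\,dy .
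\]
The integral equals $\phi(x/(2\lambda t))+O((\lambda^2t)^{-1})$. Write $R=\lambda\rho$. Since $d\le3$, we obtain $k_\rho=m_\rho+e_\rho$ with
\begin{equation}\label{kernel}
m_\rho(t,x)=\rho^{-3/2}e^{i|x|^2/(4t)}a_\rho(t,x),\qquad \nm{e_\rho}_{L^1L^\infty}\lesssim\rho^{-1/2}(\lambda^2\rho)^{-1}.
\end{equation}
Here $a_\rho$ is smooth and supported in $\rho/2\le t\le2\rho$, $R/4\le|x|\le16R$, and $|\partial_t^ka_\rho|\lesssim\rho^{-k}\jp\rho^{-2}$ for $k\le2$.

\smallskip\noindent\textbf{Step 2. The bound $E_1'\to E_1$.}
Truncate the sum to $\rho\le\rho_0$ and consider
\[
T_\zeta F=(1-2^{\zeta+1})\sum_\rho\rho^\zeta k_\rho*F,\qquad -1\le\re\zeta\le1 .
\]
We show, uniformly in $\rho_0$, that
\begin{equation}\label{ends}
\nm{T_\zeta}_{L^2\to L^2}\lesssim1\quad(\re\zeta=-1),\qquad
\nm{T_\zeta}_{Z_\lambda^{1,2}\to Z_\lambda^{\infty,2}}\lesssim\lambda^{-1}\quad(\re\zeta=1).
\end{equation}
Stein's interpolation theorem \cite{St}, in mixed norms, then bounds $T_0:Z_\lambda^{4/3,2}\to Z_\lambda^{4,2}$ by $C\lambda^{-1/2}$. Letting $\rho_0\to\infty$ gives the claim.

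Let $\zeta=-1+iy$ and $\Lambda=\tau+|\xi|^2-i$. The symbol of $T_\zeta$ is $(1-2^{iy})\phi(\xi/\lambda)\sum_\rho\rho^{iy}\widehat\psi(\rho\Lambda)$. We have $|\widehat\psi(\rho\Lambda)-\widehat\psi(0)|\lesssim\rho|\Lambda|$ and $|\widehat\psi(\rho\Lambda)|\lesssim(\rho|\Lambda|)^{-1}$. The sum is therefore $\widehat\psi(0)\sum_{\rho|\Lambda|\le1}\rho^{iy}+O(1)$, and the main term telescopes after multiplication by $1-2^{iy}$. This proves the first bound.

Let $\zeta=1+iy$. By \eqref{kernel}, $\sum_\rho\rho\nm{e_\rho}_{L^1L^\infty}\lesssim\lambda^{-1}$. So the errors map $L^2L^1\to L^2L^\infty$ with the required norm, which suffices by \eqref{mink} and its dual. It remains to consider the kernel $k=\sum_\rho\rho^{1+iy}m_\rho$. Choose $\vartheta\in C_c^\infty(-1,1)$ with $\sum_j\vartheta(\cdot-j)=1$. Fix $z_0\in\R^d$ and put
\[
b_j(\tau)=\sup_{|z-z_0|\le2}\Big|\int e^{-it\tau}k(t,z)\vartheta(\lambda t-j)\,dt\Big| .
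\]
We claim that
\begin{equation}\label{bj}
\sum_{j\in\mathbb Z}b_j(\tau)\lesssim\lambda^{-1}\quad\text{uniformly in $\tau$ and $z_0$.}
\end{equation}

For each $z$ only $O(1)$ values of $\rho$ contribute. For each of them, the phase $|z|^2/(4t)-t\tau$ has second derivative $\sim\lambda^2/\rho$, and the amplitude has total variation $O(\rho^{-1/2})$. Van der Corput's lemma bounds each such integral by $C\lambda^{-1}$. If $|z_0|\le100$, only $O(1)$ values of $j$ occur, and \eqref{bj} follows.

If $|z_0|>100$, only $O(1)$ values of $\rho$ occur for all $z$ together. We fix one of them. Then $R\sim|z_0|$, $R\ge6$, and $R/2-1\le j\le2R+1$. Substitute $t=(j+r)/\lambda$ with $|r|\le1$. The new phase $\Psi(r)$ satisfies
\[
\Psi'=-D_j+O(\rho^{-1}),\qquad |\Psi''|+|\Psi'''|\lesssim\rho^{-1},\qquad D_j:=\frac{\lambda|z_0|^2}{4j^2}+\frac\tau\lambda,
\]
uniformly for $|z-z_0|\le2$. Moreover $D_j-D_{j+1}\sim\rho^{-1}$. For a large constant $C$, there are $O(1)$ indices with $|D_j|\le C\rho^{-1}$, and for these we use the van der Corput bound. For the others we integrate by parts twice in $r$. Their total contribution is
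\[
\lesssim\lambda^{-1}\rho^{-1/2}\jp\rho^{-2}\sum_{|D_j|>C/\rho}D_j^{-2}\lesssim\lambda^{-1}\rho^{3/2}\jp\rho^{-2}\le\lambda^{-1}.
\]
This proves \eqref{bj}.

Now fix cubes $Q,Q'$, and let $z_0$ be the centre of $Q$ minus that of $Q'$. Given $F$ and $G$, put
\[
f_j(\tau)=\int_{Q'}|\mathcal F_t(\one_{I_j}F)(\tau,x)|\,dx,\qquad g_j(\tau)=\int_Q|\mathcal F_t(\one_{I_j}G)(\tau,x)|\,dx .
\]
By Minkowski and Plancherel, $\nm{f_j}_{L^2_\tau}\lesssim\nm F_{L^1_x(Q';L^2_t(I_j))}$, and likewise for $g_j$. We apply Plancherel in time, then Young's inequality on $\mathbb Z$ together with \eqref{bj}, and then Cauchy--Schwarz in $\tau$. This gives
\[
|\jp{k*(\one_{Q'}F),\one_QG}|\lesssim\int\sum_{|j-(j_2-j_1)|\le1}b_jf_{j_1}g_{j_2}\,d\tau
\lesssim\lambda^{-1}\nm{\one_{Q'}F}_{Z_\lambda^{1,2}}\nm{\one_QG}_{Z_\lambda^{1,2}} .
\]
Summation over $Q$ and $Q'$ completes the proof of \eqref{ends}.

\smallskip\noindent\textbf{Step 3. The bound $E_2'\to E_1$.}
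Let $M_\rho=\lambda^2\rho$ for $\rho\le\lambda^{-1}$, $M_\rho=\lambda\rho$ for $\lambda^{-1}<\rho\le1$, and $M_\rho=\rho$ for $\rho>1$. We show that
\begin{equation}\label{mixed}
\nm{k_\rho*F}_{L^2}\lesssim(\lambda\rho)^{1/2}\nm F_{L^2L^1},\qquad
\nm{k_\rho*F}_{Z_\lambda^{\infty,2}}\lesssim\rho^{-1/2}M_\rho^{-1/10}\nm F_{L^2L^1}.
\end{equation}
H\"older's inequality then gives $\nm{k_\rho*F}_{Z^{4,2}_\lambda}\lesssim\lambda^{1/4}M_\rho^{-1/20}\nm F_{L^2L^1}$. This suffices, because $\sum_\rho M_\rho^{-1/20}\lesssim1$.

The composition of $k_\rho*$ with its adjoint is convolution in time with $g(t)e^{it\Delta}\tP_\lambda^2$, where $|g(t)|\lesssim\rho e^{-|t|}$. Hence \eqref{disp} gives the first bound in \eqref{mixed}.

In the second bound, $e_\rho$ is acceptable by \eqref{kernel}. Since $\nm{m_\rho}_{L^1L^\infty}\lesssim\rho^{-1/2}\jp\rho^{-2}$, we may assume that $\rho\le1$ and that $\varepsilon:=M_\rho^{-1/5}$ is small. Fix a cube $Q$ and a function $x(t)\in Q$ which is constant on each $I_j$. We must bound $\int|m_\rho*F(t,x(t))|^2dt$ by $C\varepsilon\rho^{-1}\nm F_{L^2L^1}^2$. This quadratic form has the kernel
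\[
H(t_1,y_1,t_2,y_2)=\int m_\rho(t-t_1,x(t)-y_1)\,\overline{m_\rho(t-t_2,x(t)-y_2)}\,dt .
\]
Clearly $|H|\lesssim\rho^{-2}$, and $H=0$ for $|t_1-t_2|>2\rho$. By Schur's test in $t_1,t_2$, it is enough to prove
\begin{equation}\label{Hb}
|H|\lesssim\varepsilon\rho^{-2}\quad\text{when }|t_1-t_2|\ge\varepsilon\rho .
\end{equation}

The integral runs over the interval $J$ on which both $t-t_1$ and $t-t_2$ lie in $[\rho/2,2\rho]$. Consider an $I_j$ on which the integrand does not vanish identically. There the distances $r_i=|x(t)-y_i|$ are constants in $[R/4,16R]$. On $I_j\cap J$, the phase $\Theta=\frac{r_1^2}{4(t-t_1)}-\frac{r_2^2}{4(t-t_2)}$ satisfies
\[
|\Theta'|\sim\lambda\rho^{-2}|\ell_j|,\qquad|\Theta''|\lesssim\lambda^2\rho^{-1},\qquad \ell_j(t):=r_1(t-t_2)-r_2(t-t_1).
\]
The function $\ell_j$ is affine, and $|\ell_j(t_1)|\ge\varepsilon R\rho/4$. If the set $J_j=\{t\in J:|\ell_j(t)|\le\varepsilon^2R\rho\}$ is non-empty, then $|\ell_j'|\gtrsim\varepsilon R$. So $J_j$ is an interval of length $O(\varepsilon\rho)$.

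If $R\le1$, at most three indices $j$ occur, and we remove each $J_j$ from $J$. If $R>1$, we remove $J_j$ for just one $j$. In that case any two of the functions $\ell_j$ differ by at most $8\rho$ on $J$, while $\varepsilon^2R=M_\rho^{3/5}\ge16$.

In both cases the removed set contributes $O(\varepsilon\rho^{-2})$ to $H$. What remains consists of $O(1+R)$ intervals on which $x(t)$ is constant and $|\Theta'|\gtrsim\varepsilon^2\lambda^2$. One integration by parts bounds their total contribution by
\[
C\rho^{-3}\big((1+R)\varepsilon^{-2}\lambda^{-2}+\varepsilon^{-4}\lambda^{-2}\big)
\lesssim\rho^{-2}\varepsilon^{-4}\,\frac{1+R}{\lambda^2\rho}\lesssim\rho^{-2}\varepsilon^{-4}M_\rho^{-1}=\varepsilon\rho^{-2},
\]
where we used $R\le\lambda$. This proves \eqref{Hb}.
\end{proof}

The matching estimate for the wave equation uses only conservation of $L^2$ and the bounded speed of propagation.

\begin{proposition}\label{prop:W}
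For $F\in L^2$ we have $\nm{K_W\tP_\mu F}_{Z_\mu^{2,\infty}}\lesssim\nm F_{Z_\mu^{2,1}}$.
\end{proposition}

\begin{proof}
Call an operator $A$ on $L^2(\R^d)$ \emph{almost local} if $\nm{\one_QA\one_{Q'}}\lesssim\jp{\dist(Q,Q')}^{-d-1}$. This property is preserved under composition. Convolution with $w_\mu(x)=\mu^d\jp{\mu x}^{-d-1}$ has it, uniformly in $\mu$. Put
\[
V(t)=e^{-t}e^{i\kappa t|\nabla|}\tP_\mu,\qquad V_0(t)=e^{-t}e^{i\kappa t|\nabla|}P_{\le4\mu}.
\]
On bounded sets, $|\partial_\xi^\alpha(e^{i\kappa t|\xi|}-1)|\lesssim\jp t^{|\alpha|+1}|\xi|^{1-|\alpha|}$. A dyadic decomposition in $|\xi|$ then shows that, for $\varphi\in C_c^\infty$, the kernel of $e^{i\kappa t|\nabla|}\varphi(D)$ is $O(\jp t^C\jp x^{-d-1})$. By scaling, the kernels of $V(t)$ and $V_0(t)$ are $O(w_\mu)$ for $|t|\le\mu^{-1}$.

Moreover, $V(t)$ is almost local uniformly in $t\ge0$. For $\mu=1$ this follows from the kernel bound just given. For $\mu\ge2$, non-stationary phase bounds the kernel by $Cw_\mu(x)$ when $|x|\ge2t+1$, and for closer pairs of cubes we use $\nm{V(t)}\lesssim e^{-t}$.

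Let $I,J$ be intervals of the partition, with left endpoints $t_I>t_J$. For $t\in I$ and $t'\in J$,
\[
V(t-t')=V_0(t-t_I)\,V(t_I-t_J)\,V_0(t_J-t').
\]
Hence $\sup_{t\in I}|K_W\tP_\mu(\one_JF)|\lesssim w_\mu*|V(t_I-t_J)g_J|$ for a function $g_J$ with $|g_J|\lesssim w_\mu*\int_J|F|\,dt$. For $I=J$ the supremum is $\lesssim w_\mu*\int_J|F|\,dt$, and for $t_I<t_J$ it vanishes. Therefore
\[
\nm{K_W\tP_\mu F}_{L^2_x(Q;L^\infty_t(I))}\lesssim\sum_{Q'}\jp{\dist(Q,Q')}^{-d-1}\sum_J\nm F_{L^2_x(Q';L^1_t(J))}.
\]
Take the supremum in $I$ and apply Young's inequality on $\mathbb Z^d$.
\end{proof}

\subsection{Duhamel formulae and energy inequalities}

\begin{lemma}\label{lem:dual}
For $F\in L^2$,
\[
\nm{K_SF_\lambda}_{S_\lambda}\lesssim\sup_{\nm w_{S_\lambda}\le1}|\jp{F,w}|,\qquad
\nm{K_WF_\lambda}_{W_\lambda}\lesssim\sup_{\nm w_{W_\lambda}\le1}|\jp{F,w}|,
\]
where $w$ has frequency $\lambda$. In particular, both left-hand sides are $\lesssim\nm{F_\lambda}_{L^2}$.
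\end{lemma}

\begin{proof}
Write $P=\tP_\lambda$. Let $E$ range over $E_1,E_2$ in the Schr\"odinger case. In the wave case let $E=Z_\lambda^{2,\infty}$ and $E'=Z_\lambda^{2,1}$. Put
\[
\nm u_*=\sum_E\nm u_E+\nm u_{L^\infty L^2}+\nm u_{B_\omega}.
\]
In the first case this is the $S_\lambda$ norm. In the second it dominates the $W_\lambda$ norm at frequency $\lambda$, because \eqref{besov} gives $\nm{\delta_hu}_{L^2}\lesssim(|h|^{1/2}+|h|\lambda)\nm u_{B_\omega}$. As $P_\lambda$ is bounded for $\nm\cdot_*$, it suffices to bound $\nm{KPF}_*$ by the supremum of $|\jp{F,w}|$ over $w$ of frequency $\lambda$ with $\nm w_*\le1$.

We have $\nm u_*\sim\sup_{G\in\mathcal A}|\jp{u,G}|$, where $\mathcal A=\mathcal A_1\cup\mathcal A_2\cup\mathcal A_3\subset L^2$ and
\begin{gather*}
\mathcal A_1=\{G:\nm G_{E'}\le1\text{ for some }E\},\qquad \mathcal A_2=\{G:\nm G_{L^1L^2}\le1\},\\
\mathcal A_3=\{L^{1/2}\Pi_Lg:L\ge1,\ \nm g_{L^2}\le1\}.
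\end{gather*}
We claim that $|\jp{KPG,H}|\lesssim1$ for $G,H\in\mathcal A$. This implies the lemma: for $H\in\mathcal A$, the function $w=K^*PH$ then satisfies $\nm w_*\lesssim1$ and $\jp{KPF,H}=\jp{F,w}$.

For $G,H\in\mathcal A_1$ the claim is Proposition \ref{prop:S} or \ref{prop:W}. These bounds also hold for $K^L$, uniformly in $L\ge1$. Indeed, $e^{-(L-1)|t|}$ is the Fourier transform of a probability measure, so $K^L$ is an average of the operators $e^{i\tau_0t}Ke^{-i\tau_0t}$, $\tau_0\in\R$.

Let $G\in\mathcal A_1\cup\mathcal A_2$ and $u=K^LPG$. The energy identity gives
\[
\nm u_{L^\infty L^2}^2+L\nm u_{L^2}^2\lesssim\iint|G|\,|Pu|\lesssim1+\nm u_{L^\infty L^2},
\]
so the left-hand side is $O(1)$. By Plancherel, $\nm{\Pi_LKPG}_{L^2}\lesssim\nm{K^LPG}_{L^2}\lesssim L^{-1/2}$. This proves the claim for such $G$ and all $H\in\mathcal A_2\cup\mathcal A_3$. The same argument for the adjoints, backwards in time, covers the cases with $G$ and $H$ interchanged. Finally, for $G,H\in\mathcal A_3$, Plancherel gives the bound $(LL')^{1/2}/\max\{L,L'\}\le1$.
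\end{proof}

To pass from $K$ to the usual Duhamel integral, define
\[
\mathcal Rw=\chi(t)z(t),\qquad z(t)=-e^{it\omega(D)}w(0)+\int_0^te^{i(t-t')\omega(D)}w(t')\,dt',\qquad \I=(1+\mathcal R)K .
\]
Since $(\partial_t-i\omega(D))KF=F-KF$, we have $\I F(t)=\int_0^te^{i(t-t')\omega(D)}F(t')\,dt'$ for $|t|\le1$. We again use the subscripts $S$ and $W$.

\begin{lemma}\label{lem:free}
The operator $\mathcal R_S$ is bounded on $\X$, and $\mathcal R_W$ is bounded on $\Y$. Moreover $\nm{\chi(t)e^{it\Delta}f}_\X\lesssim\nm f_{H^s}$. For real $g_0,g_1$, the function
\[
N[g_0,g_1]=\chi(t)\big(\cos(\kappa t|\nabla|)g_0+|\nabla|^{-1}\sin(\kappa t|\nabla|)g_1\big)
\]
satisfies $\nm{N[g_0,g_1]}_\Y\lesssim\nm{g_0}_{H^l}+\nm{g_1}_{H^{l-1}}$.
\end{lemma}

\begin{proof}
Put $\nm f_\circ=\nm f_{L^2}+\nm{(\partial_t-i\omega(D))f}_{L^2}$. By Lemma \ref{lem:dual}, $\nm{f_\lambda}_\circ$ dominates $\nm{f_\lambda}_{S_\lambda}$ for $\omega=\omega_S$, and $\nm{f_\lambda}_{W_\lambda}$ for $\omega=\omega_W$. Let $m=2$ in the first case and $m=1$ in the second.

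We have $(\partial_t-i\omega(D))\mathcal Rw=\chi w+\chi'z$. For $|t|\le2$,
\[
\nm{z_\lambda(t)}_{L^2_x}+\lambda^{-m}\nm{\partial_tz_\lambda(t)}_{L^2_x}\lesssim\nm{w_\lambda}_{L^\infty L^2}.
\]
Hence, for $0\le\theta\le1$,
\[
\nm{\mathcal Rw_\lambda}_\circ\lesssim\nm{w_\lambda}_{L^\infty L^2},\qquad
\nm{\delta_h\mathcal Rw_\lambda}_\circ\lesssim\nm{\delta_hw_\lambda}_{L^\infty L^2}+(|h|\lambda^m)^\theta\nm{w_\lambda}_{L^\infty L^2}.
\]
In the same way, $\nm{\chi e^{it\omega(D)}f_\lambda}_\circ\lesssim\nm{f_\lambda}_{L^2_x}$, and applying $\delta_h$ gains the factor $(|h|\lambda^m)^\theta$. For $\lambda\ge2$, $P_\lambda N$ is the real part of $\chi e^{i\kappa t|\nabla|}P_\lambda(g_0-i|\nabla|^{-1}g_1)$. The function $P_1N$ and its first two time derivatives are bounded in $L^2$ by $C(\nm{P_1g_0}_{L^2_x}+\nm{P_1g_1}_{L^2_x})$.

Square summation proves the lemma in Cases A, B and C, and for the spaces $\X_\pm$ and $\Y$ of Case D. Interpolation finishes Case D.
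\end{proof}

\subsection{Multilinear estimates}\label{sec:multi}
Let $\gamma=\frac12$ if $d=3$, and $\gamma=\frac14$ if $d\le2$. For $u$ of frequency $\lambda$,
\begin{equation}\label{L2Linf}
\nm u_{L^2L^\infty}\lesssim\lambda^\gamma\nm u_{S_\lambda}.
\end{equation}
For $d=3$ this is part of the norm. For $d\le2$, the composition of $K_S^LP_{\le4\lambda}$ with its adjoint has a kernel whose $L^1L^\infty$ norm is
\[
\lesssim L^{-1}\int\min\{\lambda^d,|t|^{-d/2}\}e^{-L|t|}\,dt\lesssim\lambda^{1/2}L^{-5/4}.
\]
For dyadic $L$ we can write $(\Pi_L-\Pi_{2L})u=K^L_SP_{\le4\lambda}g$ with $\nm g_{L^2}\lesssim L^{1/2}\nm u_{S_\lambda}$. The $L^2L^\infty$ norm of this piece is thus $\lesssim\lambda^{1/4}L^{-1/8}\nm u_{S_\lambda}$, and summing over $L$ gives \eqref{L2Linf}.

Define a symmetric function $c$ by setting, for $\nu\le\lambda$,
\[
c(\lambda,\nu)=\lambda^{-1/2}\quad\text{if }\nu>2^{-20}\lambda,\qquad c(\lambda,\nu)=\nu^\gamma\lambda^{-1}\quad\text{otherwise}.
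\]

\begin{lemma}[Trilinear estimate]\label{lem:tri}
If $v,u,u'$ have frequencies $\mu,\lambda,\nu$, then
\[
\Big|\iint v\,u\,\overline{u'}\,dx\,dt\Big|\lesssim c(\lambda,\nu)\nm v_{W_\mu}\nm u_{S_\lambda}\nm{u'}_{S_\nu}.
\]
The integral vanishes unless the two largest frequencies are comparable. If $\nu=1$ and $u'$ has Fourier support in $|\xi|\le\eta\le1$, the bound improves by the factor $\eta^{1/4}$; the same holds for $u$.
\end{lemma}

\begin{proof}
The statement on frequencies is clear, and by conjugation we may assume $\nu\le\lambda$. If $\nu>2^{-20}\lambda$, then $\mu\lesssim\lambda$. By \eqref{mink} and H\"older's inequality, the integral is at most
\[
\nm v_{Z_\lambda^{2,\infty}}\nm u_{Z_\lambda^{4,2}}\nm{u'}_{Z_\lambda^{4,2}}\lesssim\lambda^{-1/2}\nm v_{W_\mu}\nm u_{S_\lambda}\nm{u'}_{S_\nu}.
\]

Otherwise $\mu\sim\lambda$. Normalise the three norms to $1$ and let $L=2^{-8}\lambda^2$. By the temporal Fourier supports, the integral equals
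\[
\iint P^{(t)}_{>L}v\;u\,\overline{u'}+\iint P^{(t)}_{\le L}v\;u\,\overline{P^{(t)}_{>L}u'}+\iint P^{(t)}_{\le L}v\;P^{(t)}_{\le4L}u\,\overline{P^{(t)}_{\le L}u'} .
\]
Observe that
\begin{equation}\label{mod}
|\tau+|\xi|^2|\gtrsim\lambda^2\quad\text{on the Fourier supports of $P^{(t)}_{\le4L}u$ and $P^{(t)}_{>L}u'$.}
\end{equation}
These two functions are therefore $O(\lambda^{-1})$ in $L^2$. So is $P^{(t)}_{>L}v$, since $\nm{P^{(t)}_{>L}v}_{L^2}\lesssim\sup_{|h|\le1/L}\nm{\delta_hv}_{L^2}$.

In the first and third integrals we put the $O(\lambda^{-1})$ factor in $L^2$, the other high-frequency factor in $L^\infty L^2$, and the low-frequency factor in $L^2L^\infty$. By \eqref{L2Linf} both are $O(\nu^\gamma\lambda^{-1})$. By \eqref{mink} and Bernstein's inequality, the second integral is
\[
\lesssim\nm v_{Z_\lambda^{2,\infty}}\nm u_{Z_\lambda^{4,2}}\nm{P^{(t)}_{>L}u'}_{L^2L^4}\lesssim\lambda^{-1/4}\nu^{d/4}\lambda^{-1}\le\nu^\gamma\lambda^{-1}.
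\]

In each estimate above, the factor involving $u'$ is controlled by its norm in $L^2L^4$ or $L^2L^\infty$. If $u'$ has Fourier support in $|\xi|\le\eta$, Bernstein's inequality bounds these by $C\eta^{1/4}$ times the $L^2$ norm. This gives the last assertion.
\end{proof}

All dyadic sums below reduce to one elementary inequality. If $\alpha,\beta\ge0$ are not both zero, then
\begin{equation}\label{sum}
\sum_{\nu\lesssim\lambda\sim\lambda'}(\nu/\lambda)^\alpha\nu^{-\beta}|x_\nu y_\lambda z_{\lambda'}|\lesssim\nm x_{\ell^2}\nm y_{\ell^2}\nm z_{\ell^2}.
\end{equation}
Call a triple $(r,a,b)$ \emph{admissible} if
\[
a+b\ge0,\qquad r+a+b\ge-\tfrac12,\qquad r+\min\{a,b\}\ge-1,
\]
and, when $d=3$, at least one of the last two inequalities is strict.

\begin{lemma}\label{lem:adm}
Let $(r,a,b)$ be admissible. Then
\begin{equation}\label{sumc}
\sum c(\lambda,\nu)\mu^{-r}\lambda^{-a}\nu^{-b}|x_\mu y_\lambda z_\nu|\lesssim\nm x_{\ell^2}\nm y_{\ell^2}\nm z_{\ell^2},
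\end{equation}
where the sum is over triples whose two largest entries are comparable. Consequently
\begin{equation}\label{bil}
\nm{K_S(vu)}_{S^{-b}}\lesssim\nm v_{W^r}\nm u_{S^a},\qquad
\nm{K_W|\nabla|(u\overline{u'})}_{W^{-r-1}}\lesssim\nm u_{S^a}\nm{u'}_{S^b}.
\end{equation}
\end{lemma}

\begin{proof}
For $\mu\lesssim\lambda\sim\nu$, use \eqref{sum} with $(\alpha,\beta)=(a+b+\frac12,\,r+a+b+\frac12)$. For $\nu\ll\lambda\sim\mu$, use $(\alpha,\beta)=(r+a+1,\,r+a+b+1-\gamma)$. The remaining case is symmetric. This proves \eqref{sumc}.

The products $v_\mu u_\lambda$ and $u_\lambda\overline{u'_\nu}$ lie in $L^2$, and the kernel of $|\nabla|\tP_\mu$ has $L^1$ norm $O(\mu)$. Lemmas \ref{lem:dual} and \ref{lem:tri} give
\begin{equation}\label{dyad}
\begin{aligned}
\nm{K_SP_\nu(v_\mu u_\lambda)}_{S_\nu}&\lesssim c(\lambda,\nu)\nm{v_\mu}_{W_\mu}\nm{u_\lambda}_{S_\lambda},\\
\nm{K_W|\nabla|P_\mu(u_\lambda\overline{u'_\nu})}_{W_\mu}&\lesssim\mu\,c(\lambda,\nu)\nm{u_\lambda}_{S_\lambda}\nm{u'_\nu}_{S_\nu}.
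\end{aligned}
\end{equation}
Now \eqref{bil} follows from \eqref{sumc} by duality in $\ell^2$.
\end{proof}

The triple $(-\frac12,0,0)$ is admissible, and Schwartz functions belong to $S^0$. So for $v\in W^{-1/2}$ and $u\in S^0$, Lemma \ref{lem:tri} and \eqref{sumc} show that
\[
vu:=\lim_{\lambda\to\infty}(P_{\le\lambda}v)(P_{\le\lambda}u)
\]
exists as a tempered distribution. This is the meaning of the product in \eqref{Z} and \eqref{bil}. It is local in time and compatible with \eqref{scale}. The corresponding approximations of $K_S(vu)$ and $K_W|\nabla|(u\overline{u'})$ converge in $S^0$ and $W^{-1/2}$. The dyadic pieces of these two functions are therefore continuous in time, and each function lies in $C(\R;H^a)$ whenever its $\CC^a$ norm is finite.

We also need the Sobolev product rule in dyadic form. Suppose that $a_1+a_2+a_3\ge\frac d2$ and $a_i+a_j\ge0$ for $i\ne j$, and that all the latter inequalities are strict if the former is an equality. Then Bernstein's inequality and \eqref{sum} give
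\begin{equation}\label{prod}
\nm{vu}_{\CC^{-a_3}}\lesssim\nm v_{\CC^{a_1}}\nm u_{\CC^{a_2}},\qquad
\nm{vu}_{L^2H^{-a_3}}\lesssim\nm v_{\CC^{a_1}}\nm u_{L^2H^{a_2}}.
\end{equation}

\section{Multilinear estimates for the Schr\"odinger non-linearity}

\begin{theorem}\label{thm:S}
If \eqref{range} holds, then $\nm{\I_S(vu)}_\X\lesssim\nm v_\Y\nm u_\X$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:free} it suffices to estimate $w=K_S(vu)$.

\smallskip\noindent\textbf{Case A.} The triple $(l,s,-s)$ is admissible, because $s\ge0$, $l\ge-\frac12$ and $l-s>-1$. Apply \eqref{bil}.

\smallskip\noindent\textbf{Case B.} The admissible triple $(s-\frac12,s,-s)$ gives the $S^s$ bound. Since $(\partial_t-i\Delta)w=vu-w$ and $\sigma\le s$, it remains to show that
\[
\nm{vu}_{L^2H^\sigma}\lesssim\nm v_{\CC^l}\nm u_{S^s}.
\]
For $s>\frac12$ this is \eqref{prod} with exponents $(l,s,1-l)$, whose sum exceeds $\frac32$. For $s=l=\frac12$ we use
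\[
\nm{P_\nu(v_\mu u_\lambda)}_{L^2}\lesssim\nm{v_\mu}_{L^\infty L^2}\nm{u_\lambda}_{L^2L^\infty}\lesssim\mu^{-1/2}\nm v_{\CC^l}\nm u_{S^s},
\]
and note that $\nu^{-1/4}\mu^{-1/2}$ is summable over all triples with $\lambda\lesssim\max\{\mu,\nu\}$.

\smallskip\noindent\textbf{Case C.} Write $s_0=s-\theta$ and $s_1=s-2\theta$. Our choice of $\theta$ ensures that
\begin{equation}\label{cond}
0\le\theta\le1,\qquad|s_1|\le s_0,\qquad(l,s_0,-s_0)\text{ and }(-l-1,s_0,s_0)\text{ are admissible.}
\end{equation}
Indeed, if $(d,l)=(3,-\frac12)$, then $s_0=-s_1=\frac s3\in(\frac16,\frac12)$. Otherwise $s_0=l+1$ and $l\le s_1\le l+1$.

The $S^{s_0}$ bound follows from \eqref{bil}. Next, apply \eqref{dyad} to the two terms of
\[
\delta_h(v_\mu u_\lambda)=v_\mu(\cdot+h)\,\delta_hu_\lambda+(\delta_hv_\mu)\,u_\lambda,
\]
multiply by $|h|^{-\theta}$, and take the supremum in $h$. By \eqref{cond}, the triple $(l,s_1,-s_1)$ is admissible. So is $(l-\theta,s_0,-s_1)$: it has $a+b=\theta$, and the same values of $r+a+b$ and $r+\min\{a,b\}$ as $(l,s_0,-s_0)$. Hence \eqref{sumc} gives
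\[
[w]_{S^{s_1},\theta}\lesssim\nm v_{W^l}[u]_{S^{s_1},\theta}+[v]_{W^{l-\theta},\theta}\nm u_{S^{s_0}}.
\]

It remains to recover the spatial regularity. Let $A_\lambda$ denote the average over the time interval $[t,t+\lambda^{-2}]$. The equation for $w$ gives
\[
(1-i\Delta)A_\lambda w_\lambda=A_\lambda P_\lambda(vu)-\lambda^2\delta_{\lambda^{-2}}w_\lambda .
\]
Also, $A_\lambda w_\lambda-w_\lambda$ is an average of the differences $\delta_hw_\lambda$ with $0\le h\le\lambda^{-2}$. Therefore
\[
\nm{w_\lambda}_{L^\infty L^2}\lesssim\sup_{|h|\le\lambda^{-2}}\nm{\delta_hw_\lambda}_{L^\infty L^2}+\lambda^{-2}\nm{P_\lambda(vu)}_{L^\infty L^2},
\]
and so $\nm w_{\CC^s}\lesssim[w]_{S^{s_1},\theta}+\nm{vu}_{\CC^{s-2}}$. We bound the last term by \eqref{prod} with exponents $(l,s,2-s)$. Their pairwise sums are non-negative, and their total is $l+2\ge\frac d2$. Equality in the total occurs only for $(d,l)=(3,-\frac12)$. In that case $\frac12<s<\frac32$, so the pairwise sums are positive.

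\smallskip\noindent\textbf{Case D.} Condition \eqref{cond} holds for $l=-\frac12$, $\theta=\frac14$ and both $s=\frac25$ and $s=\frac35$. For $s=\frac35$ the whole argument of Case C applies. For $s=\frac25$ it applies except for the $\CC^{2/5}$ norm. That norm is dominated by the $S^{2/5}$ norm, which is estimated as in Case A. Thus, for fixed $v$, the linear map $u\mapsto K_S(vu)$ has norm $O(\nm v_\Y)$ on both $\X_-$ and $\X_+$, and hence on $\X$.
\end{proof}

\section{Multilinear estimates for the wave non-linearity}

\begin{theorem}\label{thm:W}
If \eqref{range} holds, then $\nm{\I_W|\nabla|(u\overline{u'})}_\Y\lesssim\nm u_\X\nm{u'}_\X$. If $u$ or $u'$ has Fourier support in $|\xi|\le\eta\le1$, the bound improves by the factor $\eta^{1/4}$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:free} it suffices to estimate $w=K_W|\nabla|(u\overline{u'})$. Whenever we use \eqref{dyad} or \eqref{bil}, the factor $\eta^{1/4}$ is supplied by Lemma \ref{lem:tri}.

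\smallskip\noindent\textbf{Case A.} The triple $(-l-1,s,s)$ is admissible, because $2s\ge l+\frac12\ge0$ and $s>l$.

\smallskip\noindent\textbf{Case B.} The admissible triple $(-s-\frac12,s,s)$ gives the $W^{s-1/2}$ bound. For the $\CC^l$ bound, put
\[
x_\lambda=\lambda^s\nm{u_\lambda}_{S_\lambda}+\lambda^\sigma\nm{(i\partial_t+\Delta)u_\lambda}_{L^2},
\]
and define $y_\nu$ from $u'$ in the same way. By \eqref{dyad}, the products $u_\lambda\overline{u'_\nu}$ with $2^{-20}<\nu/\lambda<2^{20}$ are handled by \eqref{sum} with $(\alpha,\beta)=(2s+\frac12,\,2s-l-\frac12)$.

Now let $\nu\le2^{-20}\lambda$; the opposite case is identical. The output frequency is $\sim\lambda$. With $L=2^{-8}\lambda^2$, write $u_\lambda\overline{u'_\nu}=F_1+F_2+F_3$, where
\[
F_1=P^{(t)}_{>L}(u_\lambda\overline{u'_\nu}),\qquad
F_2=P^{(t)}_{\le L}\big(u_\lambda\overline{P^{(t)}_{>L}u'_\nu}\big),\qquad
F_3=P^{(t)}_{\le L}\big(P^{(t)}_{\le4L}u_\lambda\,\overline{P^{(t)}_{\le L}u'_\nu}\big).
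\]

\emph{1. The term $F_1$.} On its Fourier support $|\xi|\le3\lambda\le L/2$. Split the multiplier $(1-\chi(\tau/L))(1+i(\tau-\kappa|\xi|))^{-1}$ into smooth dyadic pieces $|\tau|\sim L'\ge L$. Each piece has a kernel in time of size $O(\jp{L't}^{-2})$, uniformly in $\xi$. So the multiplier has norm $O(\lambda^{-2})$ on $L^\infty L^2$, and
\[
\lambda^{l+1}\nm{K_WF_1}_{L^\infty L^2}\lesssim\lambda^{l-1}\nm{u_\lambda}_{L^\infty L^2}\nm{u'_\nu}_{L^\infty L^\infty}\lesssim\lambda^{l-1-s}\nu^{d/2-s}x_\lambda y_\nu .
\]
This corresponds to $(\alpha,\beta)=(s+1-l,\,2s+1-l-\frac d2)$ in \eqref{sum}. Both numbers are non-negative. They vanish together only at the excluded point $(d,s,l)=(3,\frac32,\frac52)$.

\emph{2. The term $F_2$.} By Proposition \ref{prop:W}, H\"older's inequality, \eqref{mink} and \eqref{mod},
\[
\lambda^{l+1}\nm{K_WF_2}_{L^\infty L^2}\lesssim\lambda^{l+1}\nm{u_\lambda}_{Z_\lambda^{4,2}}\nm{P^{(t)}_{>L}u'_\nu}_{L^2L^4}\lesssim\lambda^{l-s-5/4}\nu^{3/4-\sigma}x_\lambda y_\nu .
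\]
Here $\alpha=s-l+\frac54>0$ and $\beta=s-l+\frac12+\sigma\ge s-\frac12\ge0$.

\emph{3. The term $F_3$.} By the bound $K_W:L^1L^2\to L^\infty L^2$ and \eqref{mod},
\[
\lambda^{l+1}\nm{K_WF_3}_{L^\infty L^2}\lesssim\lambda^{l+1}\nm{P^{(t)}_{\le4L}u_\lambda}_{L^2}\nm{u'_\nu}_{L^2L^\infty}\lesssim\lambda^{l-1-\sigma}\nu^{1/2-s}x_\lambda y_\nu .
\]
Here $\alpha=\sigma+1-l\ge0$, and $\beta=\alpha+s-\frac12>0$ by the choice of $\sigma$.

Thus \eqref{sum} applies to all three terms. In each of them the low-frequency factor is measured in $L^4_x$ or $L^\infty_x$, so Bernstein's inequality gives the factor $\eta^{1/4}$ under the support assumption.

\smallskip\noindent\textbf{Case C.} The $W^l$ bound follows from \eqref{cond} and \eqref{bil}. The triple $(\theta-l-1,s_0,s_1)$ is also admissible: it has $s_0+s_1\ge0$, and the same values of $r+a+b$ and $r+\min\{a,b\}$ as $(-l-1,s_0,s_0)$. As in Section 3, the product rule for $\delta_h$, \eqref{dyad} and \eqref{sumc} give
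\[
[w]_{W^{l-\theta},\theta}\lesssim\nm u_{S^{s_0}}[u']_{S^{s_1},\theta}+[u]_{S^{s_1},\theta}\nm{u'}_{S^{s_0}}.
\]

\noindent\textbf{Case D.} The argument of Case C used only \eqref{cond}, so it applies with $(s,\theta)=(\frac25,\frac14)$. We conclude by the embedding $\X\hookrightarrow\X_{2/5,1/4}$.
\end{proof}

\section{Proof of Theorem \ref{main}}
Define the real-bilinear maps
\[
B_1(n,u)=-i\I_S(nu),\qquad B_2(u,u')=-\im\I_W|\nabla|\re(u\overline{u'}).
\]
For $0\le t\le1$ we have $B_2(u,u)=-\int_0^t\sin(\kappa(t-t')|\nabla|)\,|\nabla|\,|u|^2\,dt'$. By uniqueness for the linear equations, the problem \eqref{Zk} is equivalent, in the class of Theorem \ref{main} and for these times, to
\begin{equation}\label{int}
u=\chi(t)e^{it\Delta}u_0^\kappa+B_1(n,u),\qquad n=N[n_0^\kappa,n_1^\kappa]+B_2(u,u).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1. The rescaled data.}
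Fix $(u_0,n_0,n_1)\in\HH^{s,l}$. Let $\eta=\kappa^{1/2}$, and let $f$ be the part of $u_0^\kappa$ with frequencies $|\xi|\le\eta$. Since $d\le3$ and $s\ge0$, we have $\nm f_{H^s}\le\nm{u_0}_{H^s}$. The square of the norm of $(u_0^\kappa-f,n_0^\kappa,n_1^\kappa)$ in $\HH^{s,l}$ is a constant times
\begin{equation}\label{small}
\kappa^{3-d}\int\Big(\one_{|\xi|>\kappa^{-1/2}}\jp{\kappa\xi}^{2s}|\widehat u_0|^2+\kappa\jp{\kappa\xi}^{2l}|\widehat n_0|^2+\kappa^3\jp{\kappa\xi}^{2l-2}|\widehat n_1|^2\Big)d\xi .
\end{equation}
We have $\kappa\jp\xi\le\jp{\kappa\xi}\le\jp\xi$ and $l\ge-\frac12$. So \eqref{small} tends to zero with $\kappa$, by dominated convergence.

If $d\le2$ or $l>-\frac12$, the convergence is uniform on bounded sets of data. For $d\le2$ this is due to the prefactor. For $l>-\frac12$ the two wave terms gain a power of $\kappa$. So does the first term, because then $s>0$, and $\jp{\kappa\xi}\lesssim\kappa^{1/2}\jp\xi$ for $|\xi|>\kappa^{-1/2}$.

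\smallskip\noindent\textbf{Step 2. Existence and analyticity.}
Let $U=\chi(t)e^{it\Delta}f$. By Lemma \ref{lem:free}, $\nm U_\X\le A$ for some $A\ge1$ that depends only on a bound for $\nm{u_0}_{H^s}$. Theorems \ref{thm:S} and \ref{thm:W} give a constant $C\ge1$, independent of $\kappa$, that bounds $B_1$ and $B_2$ and satisfies
\[
\nm{B_2(w,U)}_\Y\le CA\eta^{1/4}\nm w_\X .
\]
Put $u=U+w$. Then \eqref{int}, posed on all of $\R$, reads $(w,n)=\Gamma_0+\Gamma_1(w,n)+\Gamma_2(w,n)$, where
\begin{gather*}
\Gamma_0=\big(\chi e^{it\Delta}(u_0^\kappa-f),\ N[n_0^\kappa,n_1^\kappa]+B_2(U,U)\big),\\
\Gamma_1(w,n)=\big(B_1(n,U),\,2B_2(w,U)\big),\qquad\Gamma_2(w,n)=\big(B_1(n,w),\,B_2(w,w)\big).
\end{gather*}
We work with $w\in\X$ and real $n\in\Y$, in the norm $\nm w_\X+4CA\nm n_\Y$. The linear map $\Gamma_1$ has norm at most $\max\{\frac14,8C^2A^2\eta^{1/4}\}$, which equals $\frac14$ for small $\kappa$. The quadratic map $\Gamma_2$ is bounded in terms of $C$ and $A$. So there is $r_0=r_0(C,A)>0$ such that $\Gamma_0+\Gamma_1+\Gamma_2$ is a contraction of the closed ball of radius $2r_0$ whenever $\nm{\Gamma_0}<r_0$. By the implicit function theorem, the fixed point is a real-analytic function of $\Gamma_0$.

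By Step 1, $\nm{\Gamma_0}\to0$ as $\kappa\to0$. Fix a small $\kappa$ with $\nm{\Gamma_0}<r_0$, and keep $f$ and $U$ fixed while the data vary. Then $\Gamma_0$ is a continuous affine function of the data. We obtain solutions of \eqref{int} that depend analytically on the data in a neighbourhood $\mathcal O$. On $[0,1]$,
\[
\partial_tn=\partial_tN[n_0^\kappa,n_1^\kappa]-\kappa|\nabla|\re\I_W|\nabla|\,|u|^2 .
\]
By Theorem \ref{thm:W}, this is an analytic function of the data with values in $C([0,1];H^{l-1})$. Undoing the scaling, we obtain solutions on $[0,T]$ with $T=\kappa^2$. They lie in the uniqueness class, since $\X\times\Y\hookrightarrow S^0\times W^{-1/2}$ and this class is invariant under rescaling.

\smallskip\noindent\textbf{Step 3. Uniqueness.}
Take $\kappa=1$. Let $(u,n),(u',n')\in S^0\times W^{-1/2}$ extend two solutions with the same data. By continuity and translation invariance in time, it suffices to show that they agree on some interval $J=[0,T']$ with $0<T'\le\min\{1,T\}$. The functions $w=\one_J(u-u')\in S^0$ and $z=\one_J(n-n')\in W^{-1/2}$ satisfy
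\[
w=\one_J\big(B_1(n,w)+B_1(z,u')\big),\qquad z=\one_JB_2(w,u+u').
\]
Put $D=\nm w_{S^0}+\nm z_{W^{-1/2}}$. Each of the three bilinear terms has one factor that is independent of $J$, namely $n$, $u'$ or $u+u'$. Expand the terms dyadically and use \eqref{dyad} with the triple $(-\frac12,0,0)$. For this triple, $\alpha=\frac12$ in every application of \eqref{sum}. For a large dyadic $\lambda_0$, split the sums into three parts.
\begin{itemize}
\item The terms in which the fixed factor has frequency $>\lambda_0$ contribute $o(1)D$ as $\lambda_0\to\infty$, because its dyadic norms are square summable.
\item The terms in which that factor has frequency $\le\lambda_0$, while the largest frequency exceeds $\lambda_0^2$, contribute $O(\lambda_0^{-1/4})D$. Here we use \eqref{sum} with $\alpha=\frac14$.
\item The finitely many remaining products are supported in $J$ and are $O_{\lambda_0}(D)$ in $L^\infty L^2$. By the last assertion of Lemma \ref{lem:dual}, they contribute $O_{\lambda_0}(|J|^{1/2})D$.
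\end{itemize}
The first two bounds are uniform in $J$. Choosing first $\lambda_0$ and then $J$, we get $D\le D/2$, so $D=0$.

\smallskip\noindent\textbf{Step 4. The remaining assertions.}
If $d\le2$ or $l>-\frac12$, Steps 1 and 2 show that one value of $\kappa$ works for all data in a given ball. By uniqueness, the local solution maps then combine to an analytic map on that ball.

Finally, let the data lie in $\mathcal O\cap H^\infty$. Their translates by small $y\in\R^d$ form a $C^\infty$ family in $\mathcal O$. By uniqueness the solution map commutes with translations, so $y\mapsto(u,n,\partial_tn)(\cdot,\cdot+y)$ is $C^\infty$ near $y=0$ with values in $C([0,T];\HH^{s,l})$. Hence all spatial derivatives of the solution belong to this space.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BH} I. Bejenaru and S. Herr, \emph{Convolutions of singular measures and applications to the Zakharov system}, J. Funct. Anal. 261 (2011), 478--506.
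\bibitem{BHHT} I. Bejenaru, S. Herr, J. Holmer and D. Tataru, \emph{On the 2D Zakharov system with $L^2$ Schr\"odinger data}, Nonlinearity 22 (2009), 1063--1089.
\bibitem{BP} A. Benedek and R. Panzone, \emph{The spaces $L^p$, with mixed norm}, Duke Math. J. 28 (1961), 301--324.
\bibitem{BC} J. Bourgain and J. Colliander, \emph{On wellposedness of the Zakharov system}, Int. Math. Res. Not. (1996), no. 11, 515--546.
\bibitem{CHN} T. Candy, S. Herr and K. Nakanishi, \emph{The Zakharov system in dimension $d\ge4$}, J. Eur. Math. Soc. 25 (2023), 3177--3228.
\bibitem{CW} Z. Chen and S. Wu, \emph{Local well-posedness for the Zakharov system in dimension $d=2,3$}, arXiv:2103.15347.
\bibitem{DS} L. Domingues and R. Santos, \emph{A note on $C^2$ ill-posedness results for the Zakharov system in arbitrary dimension}, arXiv:1910.06486.
\bibitem{GTV} J. Ginibre, Y. Tsutsumi and G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. 151 (1997), 384--436.
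\bibitem{G} F. Grube, \emph{Norm inflation for the Zakharov system}, arXiv:2203.09823.
\bibitem{H} J. Holmer, \emph{Local ill-posedness of the 1D Zakharov system}, arXiv:math/0602153.
\bibitem{K} T. Kato, \emph{On nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 46 (1987), 113--129.
\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, \emph{Small solutions to nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993), 255--288.
\bibitem{KRS} C. E. Kenig, A. Ruiz and C. D. Sogge, \emph{Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. 55 (1987), 329--347.
\bibitem{OT} T. Ozawa and Y. Tsutsumi, \emph{Existence and smoothing effect of solutions for the Zakharov equations}, Publ. Res. Inst. Math. Sci. 28 (1992), 329--361.
\bibitem{P} H. Pecher, \emph{Solutions of semilinear Schr\"odinger equations in $H^s$}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 67 (1997), 259--296.
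\bibitem{RV} A. Ruiz and L. Vega, \emph{On local regularity of Schr\"odinger equations}, Int. Math. Res. Not. (1993), no. 1, 13--27.
\bibitem{S} A. Sanwal, \emph{Local well-posedness for the Zakharov system in dimension $d\leqslant3$}, arXiv:2103.09259.
\bibitem{St} E. M. Stein, \emph{Interpolation of linear operators}, Trans. Amer. Math. Soc. 83 (1956), 482--492.
\bibitem{Z} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Sov. Phys. JETP 35 (1972), 908--914.
\end{thebibliography}
\end{document}
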